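# Global well-posedness of the cubic Schrödinger equation with white noise potential on the three-dimensional torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the defocusing cubic Schrödinger equation on $\mathbb T^3$ with a renormalized spatial white noise potential is almost surely globally well-posed in the energy space, with unconditional uniqueness. The main ingredient is a pathwise Strichartz estimate for the Anderson Hamiltonian. It improves by a power of the frequency on the Burq–Gérard–Tzvetkov estimate for smooth compact manifolds.

## 1. Introduction

Let $\xi$ be real white noise on $\mathbb T^3=\mathbb R^3/\mathbb Z^3$. Let $H=\lim_{\varepsilon\to0}(-\Delta-\xi_\varepsilon+c_\varepsilon)$ be the Anderson Hamiltonian [GUZ, La], shifted by a random constant so that $H\ge1$. Put $\mathcal H^s=D(H^{s/2})$. We study

$$i\partial_tu=Hu+|u|^pu,\qquad u(0)=u_0.\tag{NLS}$$

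The energy is $\frac12\|u\|_{\mathcal H^1}^2+\frac1{p+2}\int|u|^{p+2}$. The cubic equation is the case $p=2$.

### Previous results

In two dimensions, global solutions were constructed by Debussche and Weber [DW]. The theory was developed further in [GUZ, TV, MZ1, Za]. In three dimensions the best results known to me are the following.

- Gubinelli, Ugurcan and Zachhuber [GUZ] proved *local* well-posedness of the cubic equation for data in $D(H)$.
- De Vecchi, Ji and Zachhuber [DJZ] proved global well-posedness for smoothed nonlinearities $(w*|u|^2)u$ with $0\le w\in W^{\beta,1}$. They need $\beta>17/20$ in the energy space and $\beta>0.733$ in $D(H)$. The cubic equation corresponds to $\beta=0$.
- Mouzard and Zachhuber [MZ2] constructed energy solutions on $\mathbb R^3$ by compactness, including for power nonlinearities. They obtain uniqueness only for smoothed nonlinearities with $\beta>1/2$.

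Thus uniqueness of energy solutions and global existence in $D(H)$ were open for the cubic equation.

The obstacle is linear. The Strichartz estimates of [DJZ] treat $H$ as a perturbation of order $\frac32+$ of the Laplacian. At frequency $N$ this restricts them to time intervals shorter than $N^{-3/2}$. On a smooth compact manifold one reaches time $N^{-1}$, and in three dimensions even this is only borderline for the cubic equation [BGT].

### New results

For dyadic $N\ge1$ let $\Pi_N=\mathbf 1_{[N^2,4N^2)}(H)$.

**Theorem 1.** There is an absolute constant $\kappa\in(0,\frac1{100}]$ such that, almost surely, for all $\varepsilon>0$, all dyadic $N$ and all $f\in L^2$,

$$\|e^{-itH}\Pi_Nf\|_{L^2([0,N^{-1+\kappa}];L^\infty)}\le C_{\xi,\varepsilon}\,N^{1/2+\varepsilon}\|f\|_{L^2}.$$

The exponent $1/2$ is the Euclidean one. On $[0,1]$ the theorem gives the factor $N^{1-\kappa/2+\varepsilon}$, whereas [BGT] gives $N$ on smooth manifolds. It also bounds normalized eigenfunctions with eigenvalue $\lambda$ by $C\lambda^{1/2-\kappa/4+\varepsilon}$, a power below Hörmander's bound.

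**Theorem 2.** Almost surely, the following holds for every $0<p\le2+\kappa/2$ and every $u_0\in\mathcal H^1$.

1. (NLS) has a solution $u\in C(\mathbb R;\mathcal H^1)$ that conserves mass and energy.
2. On any interval containing $0$, it is the only solution in $L^\infty_{\rm loc}\mathcal H^1$, the equation being understood in $\mathcal H^{-1}$.
3. The solution map is continuous from $\mathcal H^1$ to $C_{\rm loc}(\mathbb R;\mathcal H^1)$. For data in a bounded subset of $\mathcal H^1$,
$$\|u(t)-u'(t)\|_{L^2}\le Ce^{C|t|}\|u_0-u_0'\|_{L^2}.$$
4. If $u_0\in D(H)$, then $u\in C(\mathbb R;D(H))\cap C^1(\mathbb R;L^2)$ and $\|Hu(t)\|_{L^2}\le Ce^{C|t|}$.

We do not optimize $\kappa$, and the remaining energy-subcritical powers are not covered.

### Method

The starting point is the idea of Shao, Li and Oh [SLO]. To obtain a pathwise theory, they estimate the random Duhamel operators in operator norm, by a random tensor estimate [DNY], instead of in Hilbert–Schmidt norm. For Gaussian operators this estimate is the noncommutative Khintchine inequality. We apply it to a stationary version of the first Duhamel operator, whose Hilbert–Schmidt norm is $\gtrsim N$ but whose operator norm is small (Lemma 5). Related bounds for lattice models appear in [SSW, Bo, BDH1].

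This bound alone stops at time $N^{-1}$, when the noise begins to scatter the wave. To go further we compute the averaged resolvent from a self-consistent equation, following the scheme of Black, Drogin and Hernández [BDH2] (Lemma 6).

Passing from the average to all initial data requires a union bound over roughly $e^{N^{1+\kappa}}$ configurations. Ordinary Gaussian concentration just fails to allow this. The additional ingredient is Lemma 7: by a refined Stein–Tomas inequality, two *typical* potentials at $L^2$ distance $N^{1/2+\kappa}$ have almost the same resolvent.

## 2. Notation and quoted results

Frequencies lie in $2\pi\mathbb Z^3$, and $e_n=e^{in\cdot x}$. We write $\|\cdot\|_r$ for the $L^r$ norm, and $\|\cdot\|$ for the $L^2$ norm or the operator norm on $L^2$. Fix a smooth radial function $0\le\chi\le1$, supported in the unit ball and equal to $1$ on the ball of radius $1/2$. Let $S_L$ be the Fourier multiplier $\chi(n/L)$. A bound by $N^{s+}$ means a bound by $C_\varepsilon N^{s+\varepsilon}$ for every $\varepsilon>0$. Hölder–Besov spaces are denoted $C^s$, and $C^{s-}=\bigcap_{s'<s}C^{s'}$.

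**(A) The operator** ([GUZ]; see also [DJZ, §2.1] and [MO]). Put

$$X_\varepsilon=(1-\Delta)^{-1}\xi_\varepsilon,\qquad X_{2,\varepsilon}=(1-\Delta)^{-1}{:}|\nabla X_\varepsilon|^2{:},\qquad X_{3,\varepsilon}=2(1-\Delta)^{-1}(\nabla X_\varepsilon\cdot\nabla X_{2,\varepsilon}),$$

where the colons denote subtraction of the expectation. Let $W_\varepsilon$ be their sum, and put

$$Z_\varepsilon=c_\varepsilon-\xi_\varepsilon-\Delta W_\varepsilon-|\nabla W_\varepsilon|^2,\qquad Y_\varepsilon=(1-\Delta)^{-1}Z_\varepsilon .$$

Almost surely along a subsequence, the three fields converge to limits $X,X_2,X_3$ in $C^{1/2-},C^{1-},C^{3/2-}$ respectively. Moreover $Y_\varepsilon$ converges in $C^{3/2-}$, and the resonant part of $\nabla W_\varepsilon\cdot\nabla Y_\varepsilon$ converges in $C^{0-}$.

With $a_\varepsilon=e^{2W_\varepsilon}$, it follows that

$$a_\varepsilon Z_\varepsilon=a_\varepsilon Y_\varepsilon-\operatorname{div}(a_\varepsilon\nabla Y_\varepsilon)+\nabla a_\varepsilon\cdot\nabla Y_\varepsilon$$

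converges in $C^{-1/2-}$ to a real distribution $\mathcal Z$. For the last term one uses paralinearization and the commutator lemma of [GIP]. Set $W=X+X_2+X_3$ and $a=e^{2W}$. Then $\mathcal H^1=e^WH^1$, and the form of $H$ is

$$\langle He^Wv,e^Wv'\rangle=\int a\,\nabla v\cdot\nabla\bar v'+\mathcal Z(v\bar v').\tag{1}$$

The shift is absorbed in $\mathcal Z$. In particular $\mathcal H^1\subset L^6$, and $\mathcal H^1$ embeds compactly in $L^r$ for $r<6$. By interpolation, $\mathcal H^s=e^WH^s=H^s$ for $0\le s<1/2$.

We can write $\mathcal Z=F_0+\operatorname{div}F_1$ with bounded $F_0,F_1$. So (1) is a uniformly elliptic form with bounded coefficients. The local boundedness theorem [GT, Theorem 8.17] gives, for $u\in D(H)$ and $N\ge1$,

$$\|u\|_\infty\lesssim N^{3/2}\sup_x\big(\|u\|_{L^2(B(x,4/N))}+N^{-2}\|Hu\|_{L^2(B(x,4/N))}\big).\tag{2}$$

Hence $D(H)\subset L^\infty$ and $\|\Pi_N\|_{L^2\to L^\infty}\lesssim N^{3/2}$.

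**(B) Noncommutative Khintchine inequality** [Tr]. For Hermitian $d\times d$ matrices $B_\nu$ and independent standard Gaussians $\gamma_\nu$,

$$\mathbb P\Big(\Big\|\sum\gamma_\nu B_\nu\Big\|\ge t\Big)\le2d\exp\Big(-\frac{t^2}{2\|\sum B_\nu^2\|}\Big).$$

We also use Gaussian integration by parts, the Poincaré inequality, hypercontractivity and isoperimetry. The last says that the $r$-neighbourhood of a set of Gaussian measure at least $1/2$ has measure at least $1-e^{-r^2/2}$.

**(C) Refined Stein–Tomas inequality** [FLS, Proposition 5.1]. Let $Ef(y)=\int_{S^2}f(\omega)e^{iy\cdot\omega}d\omega$. There are $\sigma\in(0,1)$ and a family $\mathcal W=\bigcup_{j\ge0}\mathcal W_j$ of functions on $S^2$ such that

$$\|Ef\|_{L^4(\mathbb R^3)}\lesssim\Big(\sup_{w\in\mathcal W}\|E(wf)\|_\infty\Big)^\sigma\|f\|_2^{1-\sigma}.$$

The elements of $\mathcal W_j$ are normalized cutoffs to dyadic caps of size $2^{-j}$. They satisfy $\|w\|_2\lesssim1$ and $\|w\|_1\lesssim2^{-j}$, and $\#\mathcal W_j\lesssim4^j$. In particular $\|Ef\|_4\lesssim\|f\|_2$.

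**(D) Lattice points** (Landau). We have $\#\{n:|n|^2\le s\}=cs^{3/2}+O(s^{3/4})$. Thus

$$\#\{n:||n|^2-\theta|\le\mu\}\asymp N\mu\qquad\text{if }\theta\asymp N^2,\quad N^{3/4}\le\mu\lesssim N^2,\quad N\gg1.\tag{3}$$

## 3. A finite family of wave packets

For integers $\rho\ge1$, let $P_\rho$ be the projection onto the frequencies $\rho-1\le|n|<\rho$.

**Lemma 3.** The unit ball of $\operatorname{Ran}P_\rho$ contains a set $\mathcal D_\rho$ of $O(\rho^C)$ vectors such that every $u$ in this ball satisfies

$$\|u\|_4\lesssim\rho^{1/4}\Big(\rho^{-1}+\max_{d\in\mathcal D_\rho}|\langle u,d\rangle|\Big)^\sigma.$$

In particular $\|P_\rho\|_{L^2\to L^4}\lesssim\rho^{1/4}$.

*Proof.* We may assume $\rho\ge4$. Choose $\zeta(x)=\int\hat\zeta(k)e^{ik\cdot x}dk$ with $\hat\zeta\in C_c^\infty(B(0,1))$ and $|\zeta|\ge1$ on $[0,1]^3$. In polar coordinates,

$$\zeta(x)u(x)=\int_{\rho-2}^{\rho+1}r\,(Ef_r)(rx)\,dr,\qquad f_r(\omega)=r\sum_n\hat u(n)\hat\zeta(r\omega-n).$$

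The balls $B(n,1)$ are disjoint, so $\|f_r\|_{L^2(S^2)}\lesssim\|u\|$. Hence the functionals $\ell_{r,w,y}(u)=E(wf_r)(y)$ have norm $O(1)$. By Minkowski's inequality and (C),

$$\|u\|_4\lesssim\rho^{1/4}\sup_{r,w,y}|\ell_{r,w,y}(u)|^\sigma.$$

It remains to find an $O(\rho^{-1})$-net of polynomial size for these functionals. It suffices to approximate each of the $O(\rho^3)$ coefficients $\ell_{r,w,y}(e_n)$ within $O(\rho^{-5})$.

For $w\in\mathcal W_j$ the coefficients are $O(\rho2^{-j})$, so only $O(\rho^C)$ cutoffs $w$ matter. The coefficients are $O(\rho)$-Lipschitz in $(r,y)$, so we may restrict $r$ to a grid of mesh $\rho^{-6}$. For fixed $r,w,n$, the coefficient has $L^4(dy)$ norm $O(\rho)$ by (C). Together with the Lipschitz bound, this shows that the set where it exceeds $\rho^{-5}$ is covered by $O(\rho^C)$ unit balls.

Take a grid of mesh $\rho^{-6}$ in these balls and add the zero functional. The vectors representing the resulting functionals, divided by a constant, form $\mathcal D_\rho$. ∎

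## 4. The truncated operator

Let $\kappa$ be a sufficiently small absolute constant, and let $N\ge N_0(\kappa)$. Set

$$R=N^\kappa,\qquad K=NR^2,\qquad M=NR^3,\qquad\eta=N/R,\qquad T=1/\eta,$$

$$V=S_K\xi,\qquad A=-\Delta-V,\qquad\Pi^A=\mathbf 1_{[N^2/4,\,16N^2]}(A).$$

Constants in this section are deterministic. We write $x\lessapprox y$ if $x\le R^Cy$ with $C$ **independent of $\kappa$**. Such losses are beaten by any fixed negative power of $N$ once $\kappa$ is small.

**Proposition 4.** With probability at least $1-N^{-1}$, all $f\in\operatorname{Ran}\Pi^A$ satisfy

$$\|e^{-itA}f\|_{L^2([0,T];L^\infty)}\lesssim N^{1/2}\log N\,\|f\|.$$

For $\tau\in I:=[N^2/16,32N^2]$ put

$$z=\tau+i\eta,\qquad G=(A-z)^{-1},\qquad\Lambda=|\Delta+\tau|+M.$$

Let $L=C_0N$, where $C_0\ge10$ is an absolute constant fixed at the end of this section. By (3),

$$\sup_n\sum_{|m-n|\le K}\Lambda(m)^{-1}\lesssim K,\qquad\sum_{|m|\le L}\Lambda(m)^{-1}\lesssim N\log N.\tag{4}$$

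On the range of $P_\rho$ we have $\Lambda\asymp\Lambda_\rho:=|\rho^2-\tau|+M$. Direct summation gives

$$\sum_\rho\frac{\rho^{1/2}}{\Lambda_\rho}\lesssim N^{-1/2}\log N,\qquad\sum_{\rho\notin[N^{1/2},N^2]}\frac{\rho^{1/2}}{\Lambda_\rho}\lesssim N^{-1}.\tag{5}$$

By Lemma 3 and Cauchy–Schwarz,

$$\|\Lambda^{-1/2}\|_{L^2\to L^4}\lessapprox N^{-1/4}.\tag{6}$$

Write $V$ as a finite sum $\sum\gamma_\nu V_\nu$, where the $V_\nu$ are the images under $S_K$ of the real trigonometric orthonormal basis. For an operator $B$ put

$$\mathcal S[B]=\sum_\nu V_\nu BV_\nu=\sum_k\chi(k/K)^2\,e_kBe_{-k}.$$

### 4.1. The operator norm bound

**Lemma 5.** Let $\mathcal G$ be the set of potentials $V$ such that

- (G1) $\|V\|_\infty\le RK^{3/2}$;
- (G2) $\|\Lambda^{-1/2}V\Lambda^{-1/2}\|\le1/2$ for all $\tau\in I$;
- (G3) $|\langle Vd,d'\rangle|\le R(\rho\rho')^{1/4}$ for all $\rho,\rho'\le N^2$, $d\in\mathcal D_\rho$ and $d'\in\mathcal D_{\rho'}$.

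Then $\mathbb P(\mathcal G^c)\le N^Ce^{-cR}$. On $\mathcal G$,

$$\|\Lambda^{1/2}G\Lambda^{1/2}\|\lessapprox1\qquad(\tau\in I).\tag{7}$$

*Proof.* Conditions (G1) and (G3) follow from Gaussian tails and union bounds. For (G1) use a spatial grid and Bernstein's inequality. For (G3) note that the variance is at most $\|d\|_4^2\|d'\|_4^2\lesssim(\rho\rho')^{1/2}$.

For (G2) it suffices to prove the bound $1/4$ for integer $\tau$. Under (G1), the frequencies $|n|>N^2$ contribute $O(N^{-2}\|V\|_\infty)=o(1)$. With $w=\Lambda^{-1/2}\mathbf 1_{|n|\le N^2}$, the matrix

$$\sum_\nu(wV_\nu w)^2=w\,\mathcal S[w^2]\,w$$

is diagonal. By (4) its norm is $O(K/M)=O(1/R)$. Now apply (B).

Under (G2), for $u\in H^2$ and either sign,

$$\|\Lambda^{1/2}u\|\le\|\Lambda^{-1/2}(A-\tau\pm i\eta)u\|+\tfrac12\|\Lambda^{1/2}u\|+2M^{1/2}\|u\|.$$

Since $\|G\|\le1/\eta$, this gives $\|\Lambda^{1/2}G^*\|\lesssim M^{1/2}/\eta$. The adjoint $G\Lambda^{1/2}$ obeys the same bound. Applying the inequality again with $u=G\Lambda^{1/2}f$ gives $\|\Lambda^{1/2}G\Lambda^{1/2}\|\lesssim M/\eta=R^4$. ∎

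### 4.2. The averaged resolvent

By stationarity, $\mathbb EG$ is a Fourier multiplier. Denote its symbol by $g_n$. We have $\operatorname{Im}g_n\ge0$. Since $A$ is real, the kernel of $G$ is symmetric, so $g_n=g_{-n}$.

**Lemma 6.** There is a real number $\beta=O(K)$, independent of $\tau$, such that

$$|g_n|\lesssim\frac{\log N}{||n|^2-\tau-\beta|+N}\qquad(|n|\le L,\ \tau\in I).$$

*Proof. Step 1: fluctuations of the kernel.* Let $r_y=(N^2-\Delta)^{-1}\delta_y$, so that $\|r_y\|\lesssim N^{-1/2}$. Then

$$G\delta_y=r_y+w_y,\qquad w_y=G(z+N^2+V)r_y\in H^2.$$

Thus $G-\mathbb EG$ has the continuous kernel $w_y(x)-\mathbb Ew_y(x)$.

By (4), $\|\Lambda^{-1/2}N^2r_y\|^2\lesssim N\log N$. By (G1), $\|\Lambda^{-1/2}Vr_y\|\lessapprox N^{1/2}$ on $\mathcal G$. So (6) and (7) give $\|w_y\|_4\lessapprox N^{1/4}$ on $\mathcal G$.

Since $\partial_{\gamma_\nu}G=GV_\nu G$, the Poincaré inequality yields

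$$\operatorname{Var}w_y(x)\le\mathbb E\,\|S_K(G\delta_x\cdot G\delta_y)\|^2.$$

Estimate the products $rr$, $rw$, $ww$ in $L^1$, $L^{4/3}$, $L^2$ respectively, and use Bernstein's inequality. On $\mathcal G$ this gives

$$\|S_K(G\delta_x\cdot G\delta_y)\|\lessapprox K^{3/2}N^{-1}+K^{3/4}N^{-1/4}+N^{1/2}\lessapprox N^{1/2}.$$

Off $\mathcal G$ this norm is at most $N^C(1+\|V\|_\infty)^2$, which contributes negligibly. Hence $\sup_{x,y}\operatorname{Var}w_y(x)\lessapprox N$.

*Step 2: the self-consistent equation.* Gaussian integration by parts gives $\mathbb E[VG]=\mathbb E[\mathcal S[G]G]$. The operator $\mathcal S[\mathbb EG]$ is the multiplier

$$\Sigma_n=\sum_m\chi((m-n)/K)^2g_m.$$

Taking expectations in $(A-z)G=1$, we obtain

$$(|n|^2-z-\Sigma_n)g_n=1+\mathbb E\langle\mathcal S[G-\mathbb EG]\,Ge_n,e_n\rangle.$$

The map $\mathcal S$ multiplies kernels by $\mathcal C(x-y)$, where $\mathcal C=\sum_k\chi(k/K)^2e_k$ has $L^1$ norm $O(1)$. The last term is therefore bounded by

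$$\iint|\mathcal C(x-y)|\,(\operatorname{Var}w_y(x))^{1/2}\,(\mathbb E|Ge_n(y)|^2)^{1/2}\,dx\,dy\lessapprox N^{1/2}/\eta.$$

Also $|g_m|\lessapprox\Lambda(m)^{-1}+N^{-10}$ by Lemma 5, so $|\Sigma_n|\lessapprox N$ by (4). For small $\kappa$ we conclude that, for all $n$,

$$(|n|^2-z-\Sigma_n)g_n=1+O(N^{-1/3}),\qquad|\Sigma_n|\le N^{3/2}.\tag{8}$$

*Step 3: solving the equation.* For $|m|>L$, (8) gives

$$g_m=|m|^{-2}+O\big(N^2|m|^{-4}+N^{-1/3}|m|^{-2}\big).\tag{9}$$

Let $|n|\le L$. Since $g$ is even,

$$\Sigma_n-\Sigma_0=\tfrac12\sum_m\big[\chi^2(\tfrac{m+n}K)+\chi^2(\tfrac{m-n}K)-2\chi^2(\tfrac mK)\big]g_m.$$

The bracket is $O(N^2/K^2)$ and is supported where $|m|\asymp K$. By (9), $|\Sigma_n-\Sigma_0|\lesssim N^2/K=\eta/R$.

Write $z+\Sigma_0=\theta+i\Gamma$. Then $|\theta-\tau|\le N^{3/2}$ and $\eta\le\Gamma\le2N^{3/2}$, and (8) becomes

$$g_n=\frac{1+O(1/R)}{|n|^2-\theta-i\Gamma}\qquad(|n|\le L).\tag{10}$$

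By (3) there are $\gtrsim N\Gamma$ frequencies with $||n|^2-\theta|\le\Gamma$. Each of them has $\operatorname{Im}g_n\ge1/(3\Gamma)$. All other terms of $\operatorname{Im}\Sigma_0$ are nonnegative, so

$$\Gamma\ge\operatorname{Im}\Sigma_0\gtrsim N.$$

Now (3) and (10) give $\sum_{|m|\le L}|g_m|\lesssim N\log N$. Together with (9), this shows

$$\Sigma_0=\beta+O(N\log N),\qquad\beta:=\sum_{|m|>L}\chi(m/K)^2|m|^{-2}.$$

Thus $\theta=\tau+\beta+O(N\log N)$, and (10) proves the lemma. ∎

### 4.3. Stability among typical potentials

**Lemma 7.** If $V,V'\in\mathcal G$ and $\|V-V'\|_2\le N^{1/2}R$, then their resolvents satisfy

$$\|\Lambda^{1/2}(G-G')\Lambda^{1/2}\|\lessapprox N^{-\sigma/8}\qquad(\tau\in I).$$

*Proof.* Put $h=V-V'$. Since $G-G'=GhG'$, by (7) it suffices to prove this bound for $\Lambda^{-1/2}h\Lambda^{-1/2}$.

Let $N^{1/2}\le\rho\le N^2$, and let $u\in\operatorname{Ran}P_\rho$ be a unit vector. Start with the remainder $u^\flat=u$. As long as some $d\in\mathcal D_\rho$ has $|\langle u^\flat,d\rangle|>N^{-1/8}$, subtract $\langle u^\flat,d\rangle d$ from $u^\flat$. Each step decreases $\|u^\flat\|^2$ by at least $|\langle u^\flat,d\rangle|^2$. So the process stops, and by Lemma 3 it yields

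$$u=\sum_ic_id_i+u^\flat,\qquad\sum_i|c_i|\le N^{1/8},\qquad\|u^\flat\|_4\lesssim\rho^{1/4}N^{-\sigma/8}.$$

Decompose a unit vector $u'\in\operatorname{Ran}P_{\rho'}$ in the same way, with $\rho'$ in the same range. Use (G3) for the pairing of the two finite sums, and Hölder's inequality for the other terms. This gives

$$|\langle hu,u'\rangle|\lesssim(\rho\rho')^{1/4}\big(RN^{1/4}+N^{-\sigma/8}\|h\|_2\big)\lesssim(\rho\rho')^{1/4}RN^{1/2-\sigma/8}.$$

For arbitrary $\rho,\rho'$, Hölder's inequality gives $\|P_{\rho'}hP_\rho\|\lesssim(\rho\rho')^{1/4}RN^{1/2}$. Summing over $\rho,\rho'$ by Cauchy–Schwarz and (5),

$$\|\Lambda^{-1/2}h\Lambda^{-1/2}\|\lessapprox N^{1/2-\sigma/8}N^{-1/2}+N^{1/2}N^{-1/4}N^{-1/2}\lesssim N^{-\sigma/8}.\qquad∎$$

### 4.4. Proof of Proposition 4

Let $J=\lceil NR\rceil$ and $t_j=jN^{-2}\in[0,T]$ for $0\le j<J$. A *configuration* consists of points $x_j\in\mathbb T^3$ and numbers $\alpha_j\in\mathbb C$ with $\sum|\alpha_j|^2\le1$. To it we associate

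$$\Phi(\tau)=\sum_j\alpha_je^{it_j\tau}S_L\delta_{x_j},\qquad\mathcal Q(V)=\int_I\operatorname{Im}\langle G\Phi(\tau),\Phi(\tau)\rangle\,d\tau\ge0.$$

*Step 1: a free estimate.* We claim that, for $|\beta|\le N^2$,

$$\int_I\sum_n\frac{|\langle\Phi(\tau),e_n\rangle|^2}{||n|^2-\tau-\beta|+N}\,d\tau\lesssim N^3\log N.\tag{11}$$

Choose a Schwartz function $\psi\ge0$ with $\psi\ge1$ on $[-1,1]$ and $\hat\psi$ supported in $[-1,1]$. The weight in (11) is bounded by a constant times

$$\sum_\mu\mu^{-1}\psi\big((|n|^2-\tau-\beta)/\mu\big),$$

where $\mu$ is dyadic and $N\le\mu\lesssim N^2$. Extend the integral to $\mathbb R$ and expand the square. Each $\mu$ contributes at most a constant times

$$\sum_{|t_j-t_l|\le1/N}|\alpha_j\alpha_l|\,\sup_x\Big|\sum_n\chi(n/L)^2e^{i(t_j-t_l)|n|^2+in\cdot x}\Big|.$$

Poisson summation and the Euclidean dispersive estimate bound the supremum by $CN^3(1+|j-l|)^{-3/2}$. This is the standard estimate for times $O(1/N)$, as in [BGT]. Schur's test proves (11).

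*Step 2: one configuration.* Lemma 6 and (11) give $\mathbb E\mathcal Q\le C_1N^3\log^2N$. So the set

$$\mathcal A=\{V'\in\mathcal G:\mathcal Q(V')\le4C_1N^3\log^2N\}$$

has probability at least $1/2$. The map $\gamma\mapsto V$ is $1$-Lipschitz into $L^2$. By isoperimetry, outside an event of probability $e^{-NR^2/2}$ there is $V'\in\mathcal A$ with $\|V-V'\|_2\le N^{1/2}R$.

If also $V\in\mathcal G$, then Lemma 7 and (11) with $\beta=0$ give

$$|\mathcal Q(V)-\mathcal Q(V')|\lessapprox N^{-\sigma/8}\int_I\|\Lambda^{-1/2}\Phi(\tau)\|^2d\tau\lessapprox N^{3-\sigma/8}.$$

For small $\kappa$ we conclude that

$$\mathbb P\big(V\in\mathcal G,\ \mathcal Q(V)>5C_1N^3\log^2N\big)\le e^{-NR^2/2}.$$

*Step 3: all configurations.* Choose a grid of $O(N^3)$ points on which every function in $\operatorname{Ran}S_L$ attains at least half of its supremum norm. Restrict the $x_j$ to this grid, and restrict $\alpha$ to a $\frac12$-net of the unit ball of $\mathbb C^J$. There are $e^{O(NR\log N)}$ such configurations. Hence, with probability at least $1-N^{-1}$, we have $V\in\mathcal G$ and $\mathcal Q(V)\lesssim N^3\log^2N$ for all of them. We work on this event.

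Let $(\lambda_i,\varphi_i)$ be the orthonormal eigenpairs of $A$ in $\operatorname{Ran}\Pi^A$. Since $t_j\in[0,T]$, we have $\Phi=k*\Phi$ with $k(s)=Tk_0(Ts)$ for a fixed Schwartz function $k_0$. Therefore

$$\Big\|\sum_j\alpha_je^{it_jA}\Pi^AS_L\delta_{x_j}\Big\|^2=\sum_i|\langle\Phi(\lambda_i),\varphi_i\rangle|^2\lesssim\sum_i\int|k(\lambda_i-\tau)|\,|\langle\Phi(\tau),\varphi_i\rangle|^2d\tau.$$

Because $|k(s)|\lesssim\eta/(s^2+\eta^2)$, the part with $\tau\in I$ is $O(\mathcal Q(V))$. The rest is $O(1)$, by the rapid decay of $k_0$ and the bound $\|\Phi\|^2\lesssim JN^3$.

The resulting bound extends from the net to all $\alpha$ in the unit ball. By duality,

$$\sum_j\|S_Le^{-it_jA}f\|_\infty^2\lesssim N^3\log^2N\,\|f\|^2\qquad(f\in\operatorname{Ran}\Pi^A).$$

Apply this to $e^{-isA}f$ and integrate over $0\le s\le N^{-2}$. We get the proposition with $S_Le^{-itA}$ in place of $e^{-itA}$.

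*Step 4: removing $S_L$.* Let $\mathcal N$ be the norm of $e^{-itA}:\operatorname{Ran}\Pi^A\to L^2([0,T];L^\infty)$. It is finite because this space is finite-dimensional and consists of smooth functions. We have

$$1-S_L=(1-S_L)(-\Delta)^{-1}(A+V),\qquad\|(1-S_L)(-\Delta)^{-1}\|_{L^\infty\to L^\infty}\le CL^{-2}.$$

Also $\|A\Pi^A\|\le16N^2$ and $\|V\|_\infty\le N^2$. Hence

$$\mathcal N\le C(C_0)N^{1/2}\log N+17C\,C_0^{-2}\mathcal N.$$

Choosing $C_0$ large finishes the proof. ∎

## 5. Removing the truncation: proof of Theorem 1

By Borel–Cantelli, almost surely Proposition 4 holds for all large dyadic $N$. The finitely many other $N$ are covered by (2). From now on constants may depend on the realization of $\xi$. We will often use the identity $N^{3/2}K^{-1/2}=\eta$.

Let $L'=N\log N$. Let $P$ be the projection onto $|n|\le L'$, and let $Q=1-P$. Put $\|v\|_*=\|\nabla v\|+N\|v\|$.

### 5.1. The form of the truncated operator

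Set

$$W_K=S_KW,\qquad a_K=e^{2W_K},\qquad c_K=\mathbb E|\nabla S_KX|^2\lesssim K,\qquad A_K=A+c_K.$$

Then $A_K$ satisfies (1) with $W,a,\mathcal Z$ replaced by $W_K,a_K$ and

$$\mathcal Z_K=a_K\big(c_K-V-\Delta W_K-|\nabla W_K|^2\big).$$

The definitions and regularities of $X,X_2,X_3$ give

$$\mathcal Z_K=a_KU+O_{L^\infty}(K^{1/2+}),\qquad U=S_K\big({:}|\nabla X|^2{:}\big)-{:}|\nabla S_KX|^2{:}.\tag{12}$$

The field $U$ is stationary, lies in the second Wiener chaos, and has frequencies at most $2K$. In $\hat U(k)$, the terms with $l+m=k$ and $|l|,|m|\le K/4$ cancel. Hence

$$\mathbb E|\hat U(k)|^2\lesssim\sum_{\substack{l+m=k\\ \max(|l|,|m|)>K/4}}\langle l\rangle^{-2}\langle m\rangle^{-2}\lesssim K^{-1}.$$

Hypercontractivity, Bernstein's inequality and Borel–Cantelli give, almost surely,

$$\|U\|_\infty\lesssim K^{1+},\qquad\|S_{6L'}U\|_\infty\lesssim\eta N^{0+}.\tag{13}$$

Since also $|\mathcal Z(\phi)|\lesssim\|\phi\|_{W^{1,1}}$, we get

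$$|\mathcal Z(v\bar v')|+|\mathcal Z_K(v\bar v')|\lesssim N^{-3/4}\|v\|_*\|v'\|_*.\tag{14}$$

For large $N$, the form of $H+N^2$ at $e^Wv$ and the form of $A_K+N^2$ at $e^{W_K}v$ are therefore both comparable to $\|v\|_*^2$.

**Lemma 8.** If $v$ belongs to $e^{-W}\operatorname{Ran}\Pi_N$ or to $e^{-W_K}\operatorname{Ran}\Pi^A$, then

$$\|v\|_*\lesssim N\|v\|,\qquad\|Qv\|_*\lesssim N^{1/2+}\|v\|.$$

*Proof.* The first bound follows from the preceding remark. We prove the second for the first space; the other case is identical.

Let $\vartheta$ be the supremum of $\|\nabla Qv\|$ over unit vectors of the space. For such a vector $v$, define $f$ by $He^Wv=e^Wf$. Then $f$ lies in the same space, so $\|f\|\lesssim N^2$ and $\|\nabla Qf\|\lesssim\vartheta N^2$.

Put $a_0=e^{2S_NW}$. Then $a/a_0=1+O(N^{-1/2+})$ and $|\nabla a_0^{-1}|\lesssim N^{1/2+}$. Testing (1) with $v'=a_0^{-1}Qv$ gives

$$\int\frac a{a_0}\nabla v\cdot\nabla\overline{Qv}+\int a\,(\nabla v\cdot\nabla a_0^{-1})\,\overline{Qv}+\mathcal Z(v\bar v')=\int\frac a{a_0}f\,\overline{Qv}.$$

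Use (14), together with $\|Qv\|\le\|\nabla Qv\|/L'$ and $\|v'\|_*\lesssim\|\nabla Qv\|$. We obtain

$$\|\nabla Qv\|^2\lesssim N^{1/2+}\|\nabla Qv\|+|\langle Qf,Qv\rangle|\lesssim\Big(N^{1/2+}+\frac{\vartheta}{\log^2N}\Big)\|\nabla Qv\|.$$

Hence $\vartheta\lesssim N^{1/2+}$. ∎

### 5.2. An approximate intertwining

Let $b=e^{W_K-W}=1+O(K^{-1/2+})$, and let $B=\Pi^Ab$.

**Lemma 9.** For unit vectors $u\in\operatorname{Ran}\Pi_N$,

$$\|(A_KB-BH)u\|\lesssim\eta N^{0+},\qquad\|Bu-u\|\lesssim K^{-1/2+}.$$

*Proof.* Write $u=e^Wv$ and $Hu=e^Wf$, and let $\varphi=e^{W_K}v'\in H^2$. Subtracting the two versions of (1),

$$\mathcal E(u,\varphi):=\langle bu,A_K\varphi\rangle-\langle bHu,\varphi\rangle=\int(a_K-a)(\nabla v\cdot\nabla\bar v'-f\bar v')+(\mathcal Z_K-\mathcal Z)(v\bar v').$$

Since $\|a_K-a\|_\infty\lesssim K^{-1/2+}$, (14) gives the crude bound

$$|\mathcal E(u,\varphi)|\lesssim NK^{-1/2+}\|v'\|_*.\tag{15}$$

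*First estimate.* We must show $|\mathcal E(u,\varphi)|\lesssim\eta N^{0+}$ for unit vectors $\varphi\in\operatorname{Ran}\Pi^A$. Lemma 8 applies to $v$, $f$ and $v'$.

In the integral, split each of these three functions by $1=P+Q$. The terms containing a $Q$ are $O(K^{-1/2}N^{3/2+})=O(\eta N^{0+})$. For the remaining terms write

$$a_K-a=2(S_Na)(W_K-W)+O(N^{-1/2+}K^{-1/2}).$$

The first summand has frequencies at least $K/2-N>2L'$, so it contributes zero. The second contributes $O(\eta N^{0+})$.

Since $\mathcal Z\in C^{-2/3}$, interpolation gives

$$|\mathcal Z(v\bar v')|\lesssim\|v\bar v'\|_1^{1/3}\|v\bar v'\|_{W^{1,1}}^{2/3}\lesssim N^{2/3}\le\eta.$$

By (12) it remains to estimate $\int a_KUv\bar v'$. Replace $a_K,v,v'$ by $S_Na_K,Pv,Pv'$. By (13) and Lemma 8, the error is $O(KN^{-1/2+})=O(\eta)$. The product of these three factors has frequencies at most $3L'$. We may therefore replace $U$ by $S_{6L'}U$, and (13) gives $O(\eta N^{0+})$.

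*Second estimate.* Let $\Pi^+=\mathbf 1_{(16N^2,\infty)}(A)$ and $\Pi^-=\mathbf 1_{(-\infty,N^2/4)}(A)$, and put $m_\pm=\|\Pi^\pm b\,\Pi_N\|$.

For a unit vector $\psi\in\operatorname{Ran}\Pi^+$,

$$\langle bu,\psi\rangle=\langle bHu,A_K^{-1}\psi\rangle+\mathcal E(u,A_K^{-1}\psi).$$

Here $\|v'\|_*\lesssim1/N$, so (15) gives $m_+\le m_+/4+O(K^{-1/2+})$.

For a unit vector $\psi\in\operatorname{Ran}\Pi^-$,

$$\langle bu,\psi\rangle=\langle bH^{-1}u,A_K\psi\rangle-\mathcal E(H^{-1}u,\psi).$$

Here $\|v'\|_*\lesssim N$. Also $\|A_K\Pi^-\|\le N^2/2$, because $c_K+\|V\|_\infty=o(N^2)$. So (15) gives $m_-\le m_-/2+O(K^{-1/2+})$.

Thus $\|Bu-u\|\le m_++m_-+\|b-1\|_\infty\lesssim K^{-1/2+}$. ∎

### 5.3. Conclusion

Let $u(t)=e^{-itH}\Pi_Nf$ with $\|f\|\le1$. By Lemma 9, $(i\partial_t-A_K)Bu$ lies in $\operatorname{Ran}\Pi^A$ and has norm $O(\eta N^{0+})$. Duhamel's formula, Proposition 4 and $T\eta=1$ give

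$$\|Bu\|_{L^2([0,T];L^\infty)}\lesssim N^{1/2+}.$$

The same holds for the solution $\tilde u=N^{-2}Hu$. By (2) and the second estimate of Lemma 9,

$$\|u(t)\|_\infty\lesssim\|Bu(t)\|_\infty+\|B\tilde u(t)\|_\infty+\eta N^{0+}.$$

Since $T^{1/2}\eta\le N^{1/2}$, Theorem 1 follows. ∎

## 6. The nonlinear equation: proof of Theorem 2

Fix a realization for which Theorem 1 holds. Put $p_0=2+\kappa/2\ge p$, and write $F=F(u)=|u|^pu$. Solutions in $L^\infty\mathcal H^1$ are Lipschitz into $\mathcal H^{-1}$, and hence continuous into $L^2$.

**Lemma 10.** Let $u$ solve (NLS) on an interval of length at most $1$, with $\|u\|_{L^\infty\mathcal H^1}\le E_0$. Then $\|u\|_{L^{p_0}L^\infty}\le C(E_0)$.

*Proof.* Write $u_N=\Pi_Nu$. By (A), (2) and interpolation, uniformly in time,

$$\|u_N\|\lesssim N^{-1},\qquad\|u_N\|_5\lesssim N^{-1/10},\qquad\|u_N\|_\infty\lesssim N^{1/2}.$$

Divide the interval into $O(N^{1-\kappa})$ pieces of length at most $N^{-1+\kappa}$. Apply Duhamel's formula and Theorem 1 on each piece, and sum the squares:

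$$\|u_N\|_{L^2L^\infty}\lesssim N^{-\kappa/2+}+N^{\kappa/2+}\|\Pi_NF\|_{L^2L^2}.\tag{16}$$

The function $F$ is bounded in $L^{6/(p_0+1)}$. By (2), interpolation and duality, $\|\Pi_NF\|\lesssim N^{\kappa/4}$. So (16) gives the preliminary bound $\|u_N\|_{L^2L^\infty}\lesssim N^\kappa$. As $4p_0-4\le5$,

$$\|u_N\|_{L^{2p_0}L^{4p_0}}^{p_0}\le\|u_N\|_{L^2L^\infty}\|u_N\|_{L^\infty L^5}^{p_0-1}\lesssim N^{\kappa-1/10}.$$

Summing over $N$, we find that $u$ is bounded in $L^{2p_0}L^{4p_0}$. In particular $F$ is bounded in $L^2L^2$.

Since $\mathcal H^1\subset H^{1/3}\cap L^6$, interpolation gives $\|u(\cdot+y)-u\|_{L^\infty L^4}\lesssim|y|^{1/12}$. Therefore

$$\|F(\cdot+y)-F\|_{L^2L^2}\lesssim\big(1+\|u\|_{L^{2p_0}L^{4p_0}}^{p_0}\big)|y|^{1/12}.$$

Thus $F$ is bounded in $L^2H^{1/16}=L^2\mathcal H^{1/16}$. Returning to (16), we get $\|u_N\|_{L^2L^\infty}\lesssim N^{-\kappa/4}$. Finally,

$$\|u_N\|_{L^{p_0}L^\infty}^{p_0}\le\|u_N\|_{L^2L^\infty}^2\|u_N\|_{L^\infty L^\infty}^{\kappa/2}\lesssim N^{-\kappa/4}.$$

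Summing over dyadic $N$ proves the lemma. ∎

**Uniqueness and the $L^2$ estimate.** For two solutions,

$$\|F(u)-F(u')\|\lesssim\big(\|u\|_\infty^p+\|u'\|_\infty^p\big)\|u-u'\|.$$

Duhamel's formula, Lemma 10 and Gronwall's inequality give

$$\|u(t)-u'(t)\|\le Ce^{C|t|}\|u(0)-u'(0)\|,\tag{17}$$

where $C$ depends on the $L^\infty\mathcal H^1$ norms. This proves part 2.

**Existence.** Project (NLS) and its data onto $\operatorname{Ran}\mathbf 1_{[1,m]}(H)$. The resulting ordinary differential equations conserve mass and energy. Their solutions are bounded in $\mathcal H^1$, and their time derivatives are bounded in $\mathcal H^{-1}$. By Arzelà–Ascoli, a subsequence converges in $C_{\rm loc}(\mathbb R;L^r)$ for every $r<6$.

The limit solves (NLS) and conserves mass. At every time its energy is at most that of $u_0$. Restarting the construction at time $t$ and using uniqueness gives the reverse inequality, so energy is conserved.

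The potential energy is continuous in time, hence so is $\|u(t)\|_{\mathcal H^1}$. Together with weak continuity, this gives $u\in C(\mathbb R;\mathcal H^1)$. This proves part 1.

**Continuous dependence.** Let $u_{0,m}\to u_0$ in $\mathcal H^1$, and let $t_m\to t$. By (17) and the energy bound, $u_m(t_m)\to u(t)$ strongly in $L^{p+2}$ and weakly in $\mathcal H^1$. Conservation of energy gives convergence of the $\mathcal H^1$ norms, and hence strong convergence. This proves part 3.

**Data in the domain.** Let $u_0\in D(H)\subset L^\infty$. The difference $w=u-u_0$ solves

$$i\partial_tw=Hw+\big(F(u)-F(u_0)\big)+\big(Hu_0+F(u_0)\big),$$

and the last bracket lies in $L^2$. Gronwall's inequality gives $\|u(h)-u_0\|\lesssim|h|$ for $|h|\le1$. Applying (17) to $u(\cdot+h)$ and $u$, we get $\|\partial_tu(t)\|\lesssim e^{C|t|}$.

For almost every $t$ we have $u(t)\in L^\infty$, so $Hu=i\partial_tu-F(u)\in L^2$. Moreover

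$$\|F(u)\|\lesssim1+\|u\|_6^3\|u\|_\infty^{\kappa/2}\lesssim1+\|Hu\|^{\kappa/2}.$$

Hence $\|Hu(t)\|\lesssim e^{C|t|}$. In particular $u$ is locally bounded in $L^\infty$, so $t\mapsto F(u(t))$ is locally Lipschitz into $L^2$. Integrating by parts in Duhamel's formula gives $u\in C(\mathbb R;D(H))\cap C^1(\mathbb R;L^2)$. This proves part 4. ∎
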